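\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\len}{length}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\qi}[1]{\langle #1\rangle}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title{A mass formula for sextic rings}
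\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the total mass of the rings of rank six over the integers of a non-archimedean local field, each ring being weighted by its discriminant. In every characteristic the mass is given by the same explicit rational function of the size of the residue field. It is the Euler factor in the expected density of orders in sextic number fields.

Along the way we prove, in every rank, that the mass of the lifts of a finite algebra is invariant under linkage. The proof also uses a description of orders of large embedding dimension in terms of their blow-ups.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{}
Let $K$ be a non-archimedean local field with ring of integers $\cO$ and residue field $k$ of order $q$, and put $u=q^{-1}$. Serre showed in \cite{Se78} that the totally ramified separable extensions $L/K$ of degree $n$, weighted by $|\disc\cO_L|/\#\Aut(L)$, have total mass $u^{n-1}$. Bhargava \cite{Bh07} deduced a formula for all \'etale algebras of degree $n$ and used it to predict the density of discriminants of number fields. Kedlaya \cite{Ke07} reformulated this formula in terms of Galois representations, and Wood and Yasuda \cite{WY15} related it to the Hilbert scheme of points in the plane.

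These results concern maximal orders. The local factor for counting all orders is
\begin{equation}\label{mass}
m_n=\sum_R\frac{|\disc R|}{\#\Aut(R)},
\end{equation}
where $R$ runs over the isomorphism classes of commutative $\cO$-algebras that are free of rank $n$ and have non-zero discriminant. In low rank one has
\begin{equation}\label{lowrank}
\begin{gathered}
m_2=\frac1{1-u},\qquad m_3=\frac1{(1-u)(1-u^2)},\\
m_4=\frac{1-u^5}{(1-u)(1-u^2)^2(1-u^3)}.
\end{gathered}
\end{equation}
The last value rests on Nakagawa's enumeration of the orders in a quartic field \cite{Na96}, and it accounts for the constant $\zeta(2)^2\zeta(3)/\zeta(5)$ in the count of quartic orders \cite{Bh05}. For $n=5$, Bhargava \cite{Bh10} proved that the density of orders is governed by the Euler product of the sums \eqref{mass}, and he posed the problem of evaluating it in closed form. For $n\geq5$ the number of orders in a fixed field was estimated in \cite{KMT15}, but such estimates do not determine $m_n$. From $n=6$ on, one also loses the prehomogeneous vector spaces on which \cite{Bh05,Bh10} are based.

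\subsection{}
Our main result evaluates \eqref{mass} in rank six.

\begin{theorem}[\ref{main}]\label{introthm}
For every non-archimedean local field,
\[
m_6=\frac{P_6(u)}{(1-u)(1-u^3)(1-u^8)^2(1-u^{10})},
\]
where
\begin{align*}
P_6(u)={}&1+2u^2+2u^3+7u^4+6u^5+14u^6+13u^7+26u^8+24u^9+40u^{10}\\
&+34u^{11}+53u^{12}+42u^{13}+61u^{14}+46u^{15}+61u^{16}+42u^{17}\\
&+53u^{18}+34u^{19}+40u^{20}+24u^{21}+26u^{22}+13u^{23}+14u^{24}\\
&+6u^{25}+7u^{26}+2u^{27}+2u^{28}+u^{30}.
\end{align*}
\end{theorem}

The residue characteristics $2$, $3$ and $5$ are allowed, and so are fields of positive characteristic, which may have infinitely many sextic extensions. The proof goes by induction on the rank, so it also gives $m_5$. The resulting Euler products are recorded in Section \ref{apps}. Theorem \ref{introthm} is a local statement: we do not prove an asymptotic formula for the number of sextic orders over $\mathbb Z$.

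We sort the rings $R$ by their reductions. For a finite $k$-algebra $A$, let $\sigma(A)$ be the mass of the rings $R$ equipped with an isomorphism $R\otimes k\cong A$. The first ingredient of the proof holds in every rank.

\begin{theorem}[\ref{link}]\label{introlink}
Let $I$ and $J$ be ideals of finite colength in $k[[x_1,\dots,x_d]]$ that are linked by a complete intersection. Then $\sigma(k[[x]]/I)=\sigma(k[[x]]/J)$.
\end{theorem}

To prove it we write both sides as the same integral over the lifts of the complete intersection. The computation is a non-archimedean Kac--Rice formula, in the spirit of \cite{Se78,Ev06}. Theorem \ref{introlink} is an arithmetic counterpart of Buchweitz's comparison between the deformations of linked algebras \cite{Bu81}. It shows that, in rank at most six and embedding dimension at most three, $\sigma$ takes only two values on local algebras with residue field $k$. This matches what is known about the singularities of Hilbert schemes of points on a threefold \cite{Ka94,Hu21,JRS24}, which are studied by means of linkage in \cite{JRS24}.

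The second ingredient treats reductions of embedding dimension $n-1$ and $n-2$, again in every rank. We replace $R$ by the blow-up $S$ of its maximal ideal and count the rings $R$ that lead to a given $S$. Passing to an overring in this way is familiar from the cubic case \cite{BST13}, and the local rings that occur here were studied by Lipman \cite{Li71} and Sally \cite{Sa83}. For $n=6$ we obtain two linear equations, which determine the two masses left open by linkage.

Section \ref{pre} fixes notation. In Section \ref{seclink} we prove Theorem \ref{introlink} and apply it in embedding dimension three. Section \ref{secblow} deals with large embedding dimension. In Section \ref{secmain} we prove Theorem \ref{introthm} and give some examples, and Section \ref{apps} discusses densities of orders.

\section{Preliminaries}\label{pre}

We fix a uniformizer $\pi$ of $\cO$ and normalize the absolute value by $|\pi|=u$. We write
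\[
\qi{r}=1+u+\dots+u^{r-1},\qquad d_r=(1-u)(1-u^2)\cdots(1-u^r),
\]
so that $\#\GL_r(k)=q^{r^2}d_r$. Sums of positive terms take values in $[0,\infty]$ until they are shown to converge.

\subsection{Orders and masses}
An \emph{order} of rank $n$ is a commutative $\cO$-algebra $R$, free of rank $n$, such that $R\otimes K$ is \'etale. Its mass is $\mu(R)=|\disc R|/\#\Aut(R)$. The zero ring is allowed, so $m_0=m_1=1$. Serre's formula \cite{Se78} reads
\begin{equation}\label{serre}
\sum_L\mu(\cO_L)=u^{n-1},
\end{equation}
where $L$ runs over the isomorphism classes of totally ramified separable extensions of degree $n$. It implies that there are only finitely many orders of rank $n$ whose discriminant has a given valuation.

If $R\subset S$ are orders and $S/R$ has length $i$, then $|\disc R|=u^{2i}|\disc S|$. Suppose that a groupoid of orders $R$ is equivalent to the groupoid of pairs $(S,\xi)$, with $\xi$ in a finite set $\Xi(S)$, and that $R$ always has colength $i$ in the corresponding $S$. The orbit-stabilizer formula then gives
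\begin{equation}\label{switch}
\sum_R\mu(R)=u^{2i}\sum_S\mu(S)\,\#\Xi(S).
\end{equation}

\begin{definition}
A \emph{lift} of a finite $k$-algebra $A$ is an order $R$ together with an isomorphism $\iota\colon R/\pi R\to A$. We set
\[
\sigma(A)=\sum_{(R,\iota)}\frac{|\disc R|}{\#\Aut(R,\iota)}=\#\Aut(A)\sum_{R/\pi R\cong A}\mu(R).
\]
\end{definition}

\subsection{Local algebras}
By a \emph{local algebra} we mean a finite local $k$-algebra $A$ with residue field $k$. We write $\fm_A$ for its maximal ideal, $e(A)$ for its embedding dimension and $\tau(A)$ for the dimension of its socle. The maximal ideal of a power series ring over $k$ is denoted by $\fn$. For an ideal $I$ of finite colength in such a ring, $\sigma(I)$ and $\tau(I)$ refer to the quotient by $I$.

Let $\ell_{n,e}$ be the total mass of the orders whose reduction is a local algebra of dimension $n$ and embedding dimension $e$, and let $\ell_n=\sum_e\ell_{n,e}$. The maximal ideal of such an algebra has $q^{e(n-1)}d_e$ minimal systems of generators. Hence
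\begin{equation}\label{ideals}
\ell_{n,e}=\frac{u^{e(n-1)}}{d_e}\sum_I\sigma(I),
\end{equation}
where $I$ runs over the ideals $I\subset\fn^2$ of colength $n$ in $k[[x_1,\dots,x_e]]$.

\subsection{Generating series}
A \emph{monogenic quotient of degree $j$} of an order $S$ is a pair consisting of a monic polynomial $\Phi\in k[x]$ of degree $j$ and a surjection of $\cO$-algebras $S\to k[x]/(\Phi)$. Let $g_{n,j}$ be the sum, over all orders $S$ of rank $n$, of $\mu(S)$ times the number of such pairs. Let $c_{n,j}$ be the part of this sum in which $S$ is local and $\Phi=x^j$. Put
\[
M(t)=\sum_{n\geq0}m_nt^n,\qquad L(t)=\sum_{n\geq1}\ell_nt^n,\qquad C(t,y)=\sum_{n\geq j\geq1}c_{n,j}t^ny^j.
\]
A superscript $(f)$ denotes the same series for the unramified extension $\cO_f$ of degree $f$, whose residue field we call $k_f$.

\begin{lemma}\label{series}
We have
\[
M(t)=\exp\sum_{f\geq1}\frac{L^{(f)}(t^f)}f,\qquad
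\sum_{n,j\geq0}g_{n,j}t^ny^j=M(t)\prod_P\bigl(1+C^{(f)}(t^f,y^f)\bigr),
\]
where $P$ runs over the monic irreducible polynomials in $k[x]$ and $f=\deg P$.
\end{lemma}

\begin{proof}
An order is uniquely a product of local orders, and discriminants are multiplicative. A local order together with an identification of its residue field with $k_f$ is the same as a local $\cO_f$-order with residue field $k_f$. The normalized absolute values of the two discriminants agree. Since there are $f$ identifications, the first formula follows.

Let $\Phi=\prod_P P^{j_P}$. A surjection $S\to k[x]/(\Phi)$ amounts to a decomposition $S=S'\times\prod_{P\mid\Phi}S_P$ with each $S_P$ local, together with surjections $S_P\to k[x]/(P^{j_P})\cong k_f[z]/(z^{j_P})$. Each of these identifies the residue field of $S_P$ with $k_f$ and is then $\cO_f$-linear. This gives the second formula.
\end{proof}

\subsection{Linkage}\label{prelink}
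Let $\fc\subset k[[x_1,\dots,x_d]]$ be generated by a regular sequence of length $d$, and let $I\supset\fc$. The ideal $J=\fc:I$ is said to be \emph{linked} to $I$ by $\fc$. By duality over the Gorenstein ring $k[[x]]/\fc$, we have $I=\fc:J$, the colengths of $I$ and $J$ add up to that of $\fc$, and $\tau(J)$ is the minimal number of generators of $I/\fc$. We allow the unit ideal, and call $I$ \emph{licci} if a chain of links joins it to the unit ideal.

Every ideal $I$ of finite colength in $k[[x,y]]$ is licci \cite{PS74}, and this holds over a finite field as well. Indeed, if $I$ has $r\geq2$ minimal generators, prime avoidance lets us choose them so that the first two form a regular sequence. If $r=2$ the link is the unit ideal. Otherwise it has $\tau=r-2$, hence $r-1$ generators by the Hilbert--Burch theorem. Adding $z^j$ to each regular sequence shows that $(I,z^j)\subset k[[x,y,z]]$ is licci too.

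\section{Masses and linkage}\label{seclink}

\subsection{Invariance of the mass}
We need the following theorem of Tate \cite[Appendix]{MR70}. Let $T=\cO[[x_1,\dots,x_d]]/(F_1,\dots,F_d)$ be an order, and let $\Jac_F$ be the Jacobian determinant of $F$. Then the dual of $T$ under the trace form is $\Jac_F^{-1}T$.

\begin{theorem}\label{link}
If $I$ and $J$ are linked ideals in $k[[x_1,\dots,x_d]]$, then $\sigma(I)=\sigma(J)$. In particular $\sigma(I)=1$ if $I$ is licci.
\end{theorem}

\begin{proof}
Let the link be given by $\fc=(f_1,\dots,f_d)$, of colength $N$. After truncating we may assume that the $f_i$ are polynomials. Fix an integer $D>N$ that bounds their degrees. Let $\cF$ be the set of $d$-tuples $F$ of polynomials over $\cO$ of degree at most $D$ that reduce to $f$, with its Haar probability measure. Each $T_F=\cO[[x]]/(F)$ is free of rank $N$ over $\cO$. Let $\cF^\circ$ be the set of $F$ for which $T_F$ is an order.

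For $F\in\cF^\circ$, consider the ideals $\tilde I\subset T_F$ that reduce to $I/\fc$ and have $\cO$-free quotient. They are finite in number, since each is determined by a factor of $T_F\otimes K$. The annihilator $\tilde J$ of $\tilde I$ also has free quotient. Its reduction lies in $J/\fc$, and the two are equal because they have the same dimension. Thus $\tilde I\mapsto\tilde J$ is a bijection onto the corresponding set for $J$, and it suffices to prove that
\begin{equation}\label{symm}
\sigma(I)=\int_{\cF^\circ}\sum_{\tilde I}\#\bigl(T_F/(\tilde I+\tilde J)\bigr)\,dF.
\end{equation}

Let $A=k[[x]]/I$ and $n=\dim A$, and fix a lift $(R,\iota)$ of $A$. Let $\Omega\subset R^d$ be the coset of $\pi R^d$ that lies over $(x_1,\dots,x_d)\in A^d$, with its Haar probability measure. A zero $a\in\Omega$ of $F$ defines a surjection $T_F\to R$ whose kernel is one of the ideals $\tilde I$. Each $\tilde I$ arises from exactly one isomorphism class of lifts, and from exactly $\#\Aut(R,\iota)$ zeros.

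View $R\otimes K$ as a factor of $T_F\otimes K$. Then $\tilde J=T_F\cap(R\otimes K)$ is an ideal of $R$ with quotient $T_F/(\tilde I+\tilde J)$. The trace dual of $R$ is the intersection of $R\otimes K$ with the trace dual of $T_F$, so it equals $\Jac_F(a)^{-1}\tilde J$ by Tate's theorem. Taking indices gives
\[
\#\bigl(T_F/(\tilde I+\tilde J)\bigr)=|\disc R|\cdot\#\bigl(R/\Jac_F(a)R\bigr).
\]
Therefore \eqref{symm} follows once we show, for every lift, that
\begin{equation}\label{rice}
\int_{\cF^\circ}\ \sum_{a\in\Omega,\ F(a)=0}\#\bigl(R/\Jac_F(a)R\bigr)\,dF=1.
\end{equation}

Let $\cF_h$ be the set of $F$ such that $\pi^h\in(F,\Jac_F)$ in $\cO[[x]]$. This condition depends only on $F$ modulo $\pi^{h+1}$, and $\cF^\circ$ is the increasing union of the $\cF_h$. Fix $r>2h$. We compute in two ways the measure of
\[
E=\{(F,a)\in\cF_h\times\Omega\mid F(a)\in\pi^rR^d\}.
\]

If $(F,a)\in E$, then $\pi^h\in\Jac_F(a)R$, so the matrix $\pi^h\,dF(a)^{-1}$ has entries in $R$. By Taylor's formula, the map $b\mapsto dF(a)^{-1}(F(a+b)-F(a))$ is then a bijective isometry of $\pi^{h+1}R^d$ for the $\pi$-adic metric. Hence the coset $a+\pi^{h+1}R^d$ contains exactly one zero of $F$, and the part of it on which $F$ takes values in $\pi^rR^d$ has measure
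\[
u^{nd(r-1)}\,\#\bigl(R/\Jac_F(a)R\bigr).
\]
The ideal $\Jac_F(a)R$ is constant on this coset. So the measure of $E$ is $u^{nd(r-1)}$ times the integral in \eqref{rice} restricted to $\cF_h$.

Now fix $a\in\Omega$. The polynomials in $a$ of degree at most $D$ span $R$, so $F\mapsto F(a)$ is a surjective affine map $\cF\to\pi R^d$. Let $\nu_a$ be the Haar probability measure on its zero fiber. The condition $F(a)\in\pi^rR^d$ has probability $u^{nd(r-1)}$, and it says that $F$ is congruent modulo $\pi^r$ to a point of that fiber. So the measure of $E$ is also
\[
u^{nd(r-1)}\int_\Omega\nu_a(\cF_h)\,da.
\]
By monotone convergence, \eqref{rice} reduces to the claim that $\nu_a(\cF^\circ)=1$ for every $a$.

Since $R\otimes K$ is \'etale and generated by $a$, the tuple $a$ defines a set $Z$ of $n$ distinct points of $\overline K^d$. Let $W$ be the space of polynomials of degree at most $D$ that vanish on $Z$. For any $y\in\overline K^d$, some product of at most $n$ affine linear forms vanishes on $Z\setminus\{y\}$ and not at $y$. Hence elements of $W$ have arbitrary $1$-jet at $y$ if $y\notin Z$, and arbitrary differential at $y$ if $y\in Z$. Having a degenerate zero at $y$ is thus a condition of codimension $d+1$ on $W^d$ in the first case, and of codimension one in the second.

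It follows that $K[x]/(F)$ is \'etale for $F$ outside a proper Zariski closed subset of $W^d$, and then its quotient $T_F\otimes K$ is \'etale. Such a subset is null for $\nu_a$, which is a Haar measure on a coset of a lattice in $W(K)^d$. This proves the claim.
\end{proof}

\subsection{Embedding dimension three}
By Theorem \ref{link} and Section \ref{prelink}, we have $\sigma(A)=1$ whenever $e(A)\leq2$. We now work in $k[[x,y,z]]$ and put $\sigma_4=\sigma(\fn^2)$. We start with two families of links.

\begin{lemma}\label{famA}
Let $B=k[[x,y]]/(f,g)$ be a finite complete intersection different from $k$, and let $v$ generate its socle. For $c\in k$ and $j\geq2$, the ideal $(f,g,xz,yz,z^j-cv)$ is licci.
\end{lemma}

\begin{proof}
In $B[z]/(z^j-cv)$ we have $z^j\fm_B=0$. So $\sum_{i<j}b_iz^i$ annihilates $z\fm_B$ if and only if $b_i\in kv$ for all $i\leq j-2$. The link by $(f,g,z^j-cv)$ is therefore $(f,g,v,z^{j-1})$, which is licci by Section \ref{prelink}.
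\end{proof}

\begin{lemma}\label{famB}
Let $Q\in k[x,y]$ be a non-zero quadratic form and let $j\geq3$. Each of the ideals
\[
(Q,xz,yz,z^2)+(x,y)^3,\qquad (x^2,xy,y^2,xz,yz,z^j)
\]
is joined to $\fn^2$ by two links.
\end{lemma}

\begin{proof}
Since $\mathbb P^1(k)$ has at least three points, we may assume that $c=Q(0,1)\neq0$. The ring $D=k[[x,y,z]]/(Q+yz,xz)$ is a complete intersection of dimension one. Its minimal primes are $\fb=(x,cy+z)$, $(x,y)$ and the minimal primes over $(Q,z)$. The element $yz$ is non-zero and is killed by $\fb$. As $D$ is Cohen--Macaulay and $D/\fb=k[[y]]$, its annihilator is exactly $\fb$. Moreover $(Q,xz,yz)=(Q,z)\cap(x,y)$, so a non-zero-divisor of $D$ remains one on $D/(yz)$.

Fix a non-zero-divisor $g\in\fn$ of $D$. For any non-zero-divisor $h\in\fn$, put $I_h=(yz)+h\fn\subset D$. We claim that
\begin{equation}\label{colon}
(gh):I_h=(gh)+\bigl(\fb\cap((g):\fn)\bigr).
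\end{equation}
The inclusion $\supset$ is clear. Let $a$ lie in the left hand side. Cancelling $h$ gives $a\in(g):\fn$. Also $ayz=ght$ for some $t$, and $t=t'yz$ because $gh$ is a non-zero-divisor modulo $yz$. Thus $a-ght'\in\fb$, which proves \eqref{colon}.

The right hand side of \eqref{colon} does not change if we multiply $h$ by a unit or add an element of $\fb$ to it. So all non-zero-divisors $h$ that map to a uniformizer of $D/\fb$ give ideals $I_h$ with a common link. The choice $h=x+z$ gives $\fn^2$, and $h=x^2+z$ gives the first ideal of the statement. For $Q=y^2$, the choice $h=x+y+z^{j-1}$ gives the second.
\end{proof}

\begin{proposition}\label{three}
Let $A$ be a local algebra with $e(A)=3$ and $\dim A\leq6$. Then $\sigma(A)=1$ if $\tau(A)\leq2$. Otherwise $\tau(A)=3$ and $\sigma(A)=\sigma_4$.
\end{proposition}

\begin{proof}
Write $A=k[[x,y,z]]/I$ and $U=\fm_A/\fm_A^2$. The Hilbert function of $A$ is $(1,3)$, $(1,3,1)$, $(1,3,1,1)$ or $(1,3,2)$. In the first case $I=\fn^2$. In the other cases we use the fact that a Gorenstein quotient of $k[[x,y]]$ is a complete intersection.

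\emph{Case $(1,3,1)$.} Multiplication is a symmetric bilinear form $\beta$ on $U$ of rank $4-\tau(A)$. If the rank is three, then $\beta$ is not alternating, so we can choose $z$ with $\beta(z,z)\neq0$ and $x,y$ orthogonal to $z$. If the rank is two, we choose $z$ in the radical. In both cases Lemma \ref{famA} applies with $j=2$. If the rank is one, Lemma \ref{famB} applies with $j=3$.

\emph{Case $(1,3,1,1)$.} Let $\beta$ be the product $U\times U\to\fm_A^2/\fm_A^3$. The triple product has the form $\beta(a,b)\lambda(c)$ with $\lambda\neq0$. It is symmetric, so $\beta$ is a multiple of $\lambda\otimes\lambda$. Choose $x,y$ in the kernel of $\lambda$ and $z$ outside it. Then $z^2,z^3$ span $\fm_A^2$, and after subtracting multiples of $z^2$ from $x$ and $y$ we have $xz=yz=0$.

The products $x^2,xy,y^2$ lie in $kz^3$ and define a form of rank $3-\tau(A)$ on the span of $x$ and $y$. In rank two, Lemma \ref{famA} applies with $j=3$. In rank one we may take $y$ in the socle. Then $A/(y)$ is Gorenstein, and Lemma \ref{famA} applies with $c=0$ and $j=2$ after exchanging $y$ and $z$. In rank zero, Lemma \ref{famB} applies with $j=4$.

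\emph{Case $(1,3,2)$.} Here $I=I_2+\fn^3$, where $I_2$ is a four-dimensional space of quadrics. Its annihilator $V$ is a two-dimensional space of symmetric bilinear forms on $U$. If these forms have a common radical, it is a line $kz$. Then $\tau(A)=3$, and $I$ is the first ideal of Lemma \ref{famB}. From now on we assume that there is no common radical, so that $\tau(A)=2$.

Suppose that $V\otimes\bar k$ contains a form $\lambda\otimes\lambda$ of rank one. It is unique up to scaling, since two independent such forms would span $V\otimes\bar k$ and have a common radical. So we may take it to be defined over $k$. Complete it to a basis of $V$ by a form $\beta$. The restriction of $\beta$ to $\ker\lambda$ is non-zero, again because there is no common radical. If this restriction has rank two, choose $z$ orthogonal to $\ker\lambda$. Then Lemma \ref{famA} applies with $c=0$ and $j=3$.

If the restriction has rank one, choose a basis $x,y$ of $\ker\lambda$ with $y$ in its radical, and choose $z\notin\ker\lambda$ orthogonal to $x$. Then $\beta(y,z)\neq0$, and after rescaling $y$ we get
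\[
I=(xy,\ y^2,\ xz,\ x^2-yz,\ z^3).
\]
The ideal $\fc=(y^2,xz,x^2-yz+z^3)$ has colength $10$, and $I/\fc$ is generated by two elements. The link has colength four and $\tau\leq2$. So its embedding dimension is at most two, and $\sigma(A)=1$.

Suppose finally that $V\otimes\bar k$ contains no form of rank one. This means that the quadrics in $I_2$ have no common zero in $\mathbb P^2$. We claim that they generate $I$. Otherwise there is a non-zero symmetric trilinear form $t$ with $t(a,\cdot,\cdot)\in V$ for all $a\in U$. If the map $a\mapsto t(a,\cdot,\cdot)$ has rank two, its kernel is a common radical of $V$. If it has rank one, its image is spanned by a form of rank one. Both are excluded.

Choose a non-zero $a\in I_2$. The elements of $I_2$ that share a factor with $a$ lie in at most two proper subspaces, so some $b\in I_2$ is coprime to $a$. The scheme $Z=\{a=b=0\}\subset\mathbb P^2$ has degree four. Choose $c_2\in I_2$ that is non-zero at some point of $Z$, and a cubic form $c_3$ that is non-zero at every point of $Z$. Such a cubic exists over $k$, because four or fewer points impose independent conditions on cubics.

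The element $c_2+c_3\in I$ has order at most three along each line of the cone over $Z$, and order two along at least one of them. Hence $\fc=(a,b,c_2+c_3)$ has colength at most $11$. Since $I/\fc$ is cyclic, the link has colength at most five and $\tau\leq1$. The earlier cases now give $\sigma(A)=1$.
\end{proof}

\section{Masses in large embedding dimension}\label{secblow}

\subsection{The lattice attached to a local order}
Let $R$ be an order of rank $n$ whose reduction $A$ is a local algebra, and let $\fm$ be its maximal ideal. The lattice $H=\pi^{-1}\fm$ contains $1$, and $R=\cO+\pi H$. We write $H^i$ for the $\cO$-span of all products of $i$ elements of $H$.

\begin{lemma}\label{length}
Assume that $e(A)\geq3$ and that $\varepsilon=\dim\fm_A^2$ is at most one. Then $H^2/H\cong\fm^2/\pi\fm$ has length $\varepsilon$.
\end{lemma}

\begin{proof}
Lift a basis of $U=\fm_A/\fm_A^2$ to elements $x_i\in\fm$. Let $y$ lift a generator of $\fm_A^2$, with $y=0$ if $\varepsilon=0$. Write
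\[
x_ix_j=\beta_{ij}y+\pi\gamma_{ij},\qquad yx_l=\pi v_l,
\]
with $\beta_{ij}\in\cO$ and $\gamma_{ij},v_l\in R$, taking $\beta_{ij}=0$ if $\varepsilon=0$. Then $\beta_{ij}v_l+\gamma_{ij}x_l=\pi^{-1}x_ix_jx_l$. Let $\beta$ and $\gamma$ be the bilinear forms on $U$ obtained by reduction modulo $\fm$, and let $v\colon U\to A/\fm_A^2$ be given by the $v_l$. We find that
\begin{equation}\label{assoc}
\beta(a,b)v(c)+\gamma(a,b)c=\beta(a,c)v(b)+\gamma(a,c)b
\end{equation}
for all $a,b,c\in U$.

Suppose that $\beta(a,b)=0$. Since $\dim U\geq3$, there is a $c\notin kb$ with $\beta(a,c)=0$, and \eqref{assoc} gives $\gamma(a,b)=0$. Thus $\gamma(a,\cdot)$ is a multiple of $\beta(a,\cdot)$ for every $a$, which forces $\gamma$ to be a multiple of $\beta$. After adding a multiple of $\pi$ to $y$, we may assume that all $\gamma_{ij}$ lie in $\fm$. Then $\fm^2=\pi\fm+Ry$. This settles the case $\varepsilon=0$.

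For $\varepsilon=1$ it remains to show that all $v_l$ lie in $\fm$. If not, then $\pi\in\fm^3$, and the reduction of $v$ modulo $\fm_A$ is a non-zero linear form $\lambda$. By \eqref{assoc}, its kernel lies in the radical of $\beta$. Let $x$ be an $\cO$-linear combination of the $x_i$ that lifts a non-zero vector of this kernel. Then $x\fm\subset\pi\fm$, so $\pi x\in x\fm^3\subset\pi\fm^3$. This gives $x\in\fm^3$, a contradiction.
\end{proof}

Conversely, let $H$ be a lattice in an order $S$, with $1\in H$ and $\len(H^2/H)=\varepsilon\leq1$. Then $R=\cO+\pi H$ is a local order with maximal ideal $\pi H$, and
\[
\len(S/R)=\len(S/H)+n-1.
\]
Since $S\cap K=\cO$, we have $\pi^2H^2\cap\pi R=\pi^2H$. So the reduction $A$ of $R$ satisfies $\dim\fm_A^2=\varepsilon$. The next lemma classifies these lattices.

\begin{lemma}\label{mono}
Let $j\geq4$. Let $H\ni1$ be a lattice of colength $j-2$ in an order $S$, such that $H$ generates $S$ and $H^2/H$ has length one. Then $H$ is the preimage of $k+kx$ under a monogenic quotient of degree $j$. Conversely, every such preimage has these properties, and it comes from exactly $q^2-q$ monogenic quotients.
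\end{lemma}

\begin{proof}
Let $\beta\colon H\times H\to H^2/H\cong k$ be the product, and let $\theta\in H^2$ map to $1$. Modulo $H^2$ we have $abc=\beta(a,b)\theta c$. This expression is symmetric in $a,b,c$. It is not identically zero, because $H^2\neq S$ implies $H^3\neq H^2$. Hence $\beta$ has rank one.

Choose $\zeta\in H$ outside the radical $H_0$ of $\beta$. Then $H=H_0+\cO\zeta$, $\pi\zeta\in H_0$ and $H_0H\subset H$. It follows that $H^i=H^{i-1}+\cO\zeta^i$ and $\pi\zeta^i\in H^{i-1}$ for $i\geq2$. Consequently $S/H^i$ has length $j-1-i$ for $1\leq i\leq j-1$.

Let $\psi\colon S\to S/H^{j-2}\cong k$ be the projection. The radical $\ff$ of the pairing $\psi(ab)$ is an ideal containing $\pi S$, and the pairing is perfect on $B=S/\ff$. We have $\psi(\zeta^i)=0$ for $i\leq j-2$ and $\psi(\zeta^{j-1})\neq0$. So $1,\zeta,\dots,\zeta^{j-1}$ are linearly independent in $B$. On the other hand, $H$ is orthogonal to $H^{j-3}$, which has colength two. So the image $\bar H$ of $H$ in $B$ has dimension at most two, and
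\[
j\leq\dim B\leq\dim\bar H+\len(S/H)\leq j.
\]
Equality holds throughout. Therefore $\ff\subset H$, $B=k[\zeta]$ and $\bar H=k+k\zeta$.

Conversely, let $H$ be the preimage of $k+kx$. Then $H^i$ is the preimage of the polynomials of degree at most $i$, so $H$ has the stated properties. The kernel of the surjection is the largest ideal of $S$ contained in $H$, and $H$ determines $x$ up to an affine substitution.
\end{proof}

\subsection{The recursion}
Put $G_{n,j}=g_{n,j}/(q^2-q)$ and
\begin{equation}\label{defZ}
Z_n=\sum_{j=4}^nu^{2(n+j-3)}G_{n,j}+\sum_{i=2}^nu^{2n+i-5}m_{n-i}.
\end{equation}
Let $N_n$ be the sum, over the orders $S$ of rank $n$, of $\mu(S)$ times the number of hyperplanes in $S/\pi S$ that contain $1$ and are not subalgebras. The subalgebras of codimension one are the subspaces $k+\ff$, where $\ff$ is an ideal of codimension two, and $\ff$ is recovered as the conductor. A two-dimensional algebra has $q^2-q$ generators. So if $m_n$ is finite, then
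\begin{equation}\label{defN}
N_n=u^{2-n}\qi{n-1}\,m_n-G_{n,2}.
\end{equation}

We recall some facts from \cite[\S1]{Li71}. Let $R$ be a local order with maximal ideal $\fm$ and residue field $k$. Its blow-up $S=\bigcup_i(\fm^i:\fm^i)$ is an order, and $\fm S=gS$ for some $g\in S$. The multiplicity of $R$ is $\len(S/gS)$. One has $\dim\fm/\fm^2\leq\len(S/gS)$, with equality if and only if $\fm=gS$.

\begin{proposition}\label{recursion}
We have
\begin{align*}
\ell_{n,n-1}&=u^{2n-2}m_n&&\text{for }n\geq4,\\
\ell_{n,n-2}&=u^{2n}N_n+Z_n&&\text{for }n\geq5.
\end{align*}
\end{proposition}

\begin{proof}
If $e(A)=n-1$, Lemma \ref{length} shows that $H$ is an order. So the rings in question are the rings $\cO+\pi S$, with $S$ an arbitrary order, and \eqref{switch} gives the first formula.

Let $e(A)=n-2$. Then $H^2/H$ has length one, and $\dim\fm/\fm^2=n-1$. Suppose first that $H$ is integral over $\cO$. Let $S$ be the order it generates, and let $j-2$ be the length of $S/H$. If $j=3$, then $H$ is the preimage of a hyperplane that contains $1$ and is not a subalgebra, and every such hyperplane occurs. These rings contribute $u^{2n}N_n$. If $j\geq4$, Lemma \ref{mono} gives the contribution $u^{2(n+j-3)}G_{n,j}$.

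Suppose now that $H$ is not integral. Let $S$ be the blow-up of $R$, with $\fm S=gS$. Then $gS$ strictly contains $\pi S$, so $\len(S/gS)\leq n-1$. By the facts recalled above, equality holds and $\fm=gS$. The element $\varpi=\pi/g$ generates an ideal of colength one in $S$. Hence $S=S'\times\cO_L$, where $L/K$ is totally ramified of some degree $i$, and $\varpi$ is a unit in $S'$ and a uniformizer in $\cO_L$. We have $i\geq2$, because $\fm$ lies in every maximal ideal of $S$.

Conversely, start from such a decomposition $S=S'\times\cO_L$ with $i\geq2$, choose $\varpi$ as above and put $g=\pi/\varpi$. Then $R=\cO+gS$ is a local order of colength $n-2$ in $S$, with maximal ideal $gS$ and blow-up $S$. We have $\len(gS/g^2S)=n-1$ and $\pi\notin g^2S$, so the reduction of $R$ has embedding dimension $n-2$. The lattice $H=\varpi^{-1}S$ is not integral. By \eqref{serre} and \eqref{switch}, these rings contribute $u^{2(n-2)}u^{i-1}m_{n-i}$.
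\end{proof}

\section{The mass formula}\label{secmain}

\subsection{The main result}
Let $P_6$ be as in Theorem \ref{introthm}, and put
\[
P_5(u)=1+u^2+u^3+3u^4+u^5+2u^6+u^7+3u^8+u^9+u^{10}+u^{12}.
\]

\begin{theorem}\label{main}
For every non-archimedean local field and every $n\leq6$, the sum \eqref{mass} converges. Its values are given by \eqref{lowrank} and by
\begin{align*}
m_5&=\frac{P_5(u)}{(1-u)(1-u^2)(1-u^3)(1-u^8)},\\
m_6&=\frac{P_6(u)}{(1-u)(1-u^3)(1-u^8)^2(1-u^{10})}.
\end{align*}
\end{theorem}

\subsection{Local masses}
Put $s=u^3\sigma_4$.

\begin{lemma}\label{table}
We have $\ell_1=1$ and $\ell_{n,1}=u^{n-1}/d_1$ for $n\geq2$. In embedding dimensions two and three the masses are as follows.
\[
\begin{array}{c|l|l}
n&d_2\,\ell_{n,2}&d_3\,\ell_{n,3}\\ \hline
3&u^4&0\\
4&u^4\qi3&u^6s\\
5&u^5(1+2u+u^2+u^3)&u^7\qi3(1+s)\\
6&u^6(2+3u+2u^2+u^3+u^4)&u^7\qi3\bigl(\qi4-u^4-u^5+(2u+u^2+u^3)s\bigr)
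\end{array}
\]
\end{lemma}

\begin{proof}
We apply \eqref{ideals}. The case $e=1$ is immediate. The number of ideals of colength $n$ in $k[[x,y]]$ is $\sum_\lambda q^{n-r(\lambda)}$, where $\lambda$ runs over the partitions of $n$ and $r(\lambda)$ is the number of parts \cite{ES87,Go90}. Exactly $q^{n-2}(q+1)$ of these ideals are not contained in $\fn^2$. This gives the column for $e=2$.

For $e=3$ we use Proposition \ref{three}. Put $b=q^2+q+1$. The ideals are counted in the following table.
\[
\begin{array}{c|c|c}
\text{Hilbert function}&\text{all ideals}&\text{ideals with }\tau=3\\ \hline
(1,3)&1&1\\
(1,3,1)&b\,(q^3+1)&b\\
(1,3,2)&b\,(q^6+q^4+q^3+q^2+1)&b^2\\
(1,3,1,1)&b\,q^5&b\,q^2
\end{array}
\]
The second row counts the points of $\mathbb P^5$ and, among them, the forms of rank one. The third row counts the points of the Grassmannian of planes in $k^6$ and, among them, the choices of $kz$ and $kQ$ in Lemma \ref{famB}. In the last row there are $b$ choices for the line $k\lambda$. In coordinates adapted to $\lambda$, the monomials $x^2,xy,y^2,xz,yz$ are arbitrary multiples of $z^3$ modulo $I$, and $\tau=3$ exactly when the first three vanish.
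\end{proof}

\subsection{Ranks at most five}\label{five}
For a rational function $\varphi(u)$, define $h_r(\varphi)$ by
\[
\sum_{r\geq0}h_r(\varphi)t^r=\exp\sum_{f\geq1}\frac{\varphi(u^f)t^f}f.
\]
Lemma \ref{table} gives $\ell_2=u/d_1$ and $\ell_3=u^2/d_2$, over every local field. We have $h_2(\ell_2)=u^2/d_2$ and $h_3(\ell_2)=u^3/d_3$, and we put
\[
\eta=h_2(\ell_3)=\frac{u^4(1+u^3)}{(1-u)(1-u^2)^2(1-u^4)}.
\]
By Lemma \ref{series} we have $m_2=1+\ell_2=1/d_1$, $m_3=m_2+\ell_3=1/d_2$, and
\begin{equation}\label{steps}
\begin{aligned}
m_4&=m_3+\ell_4+u^2/d_2,\\
m_5&=m_4+\ell_5+\ell_2\ell_3,\\
m_6&=m_5+\ell_6+\ell_2\ell_4+\eta+u^3/d_3.
\end{aligned}
\end{equation}

Let $m_n[h]$ be the finite part of \eqref{mass} in which the discriminant has valuation at most $h$. In the proof of Proposition \ref{recursion}, the discriminant of $S$ always has smaller valuation than that of $R$. So the local orders whose reduction has embedding dimension $n-1$ contribute at most $u^{2n-2}m_n[h]$ to $m_n[h]$.

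For $n=4$ all other terms in \eqref{steps} are finite. Hence $m_4[h]$ is bounded, and $m_4$ is finite. Substituting $\ell_{4,3}=u^6m_4$ gives
\[
(1-u^6)\,m_4=\frac{1+u^2+u^3+u^4+u^6}{d_2}.
\]
This is the value in \eqref{lowrank}. Comparing with Lemma \ref{table}, we get
\begin{equation}\label{vals}
s=d_3m_4=\frac{1-u^5}{1-u^2}.
\end{equation}
In particular all entries in Lemma \ref{table} are finite, and the same argument shows that $m_5$ is finite. Substituting $\ell_{5,4}=u^8m_5$ in \eqref{steps} gives
\[
(1-u^8)\,m_5=\frac{1+u^3+2u^4-u^6+u^8-2u^{10}-u^{11}-u^{14}}{(1-u^2)\,d_3}=\frac{P_5(u)}{d_3}.
\]

\subsection{Monogenic quotients}
We first treat degree two. We have $c_{n,1}=\ell_n$ and $c_{n,2}=\sum_e(q^e-1)\ell_{n,e}$. Taking the coefficient of $y^2$ in Lemma \ref{series} therefore gives
\begin{equation}\label{Gtwo}
G_{n,2}=\sum_{i=2}^n\Bigl(B_i+\sum_{e\geq1}u^{1-e}\qi e\,\ell_{i,e}\Bigr)m_{n-i},
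\end{equation}
where $\sum_iB_it^i=\frac12\bigl(L(t)^2+L^{(2)}(t^2)\bigr)$. Explicitly,
\[
B_2=1,\quad B_3=\ell_2,\quad B_4=\frac{2u^2}{d_2},\quad B_5=\ell_4+\ell_2\ell_3,\quad B_6=\ell_5+\ell_2\ell_4+\eta.
\]
The quotients of higher degree are handled by the following lemma.

\begin{lemma}\label{Zvalue}
We have $Z_5=u^7\qi3\,m_3$ and $Z_6=u^9\qi4\,m_4$.
\end{lemma}

\begin{proof}
We need $c_{n,j}$ for $n\leq6$ and $n-j\leq2$. Let $j\geq2$. Consider a local algebra $A$ of dimension $n$ and embedding dimension $e$, with a surjection onto $k[x]/(x^j)$. Choose minimal generators of $\fm_A$ that map to $x,0,\dots,0$. This presents $A$ by an ideal of colength $n$ contained in
\[
\mathfrak a=(x_1^j)+(x_2,\dots,x_e)\fn,
\]
and $\mathfrak a$ has colength $j+e-1$. To obtain $c_{n,j}$, we sum $\sigma$ over these ideals and divide by the number of choices of generators.
\begin{itemize}
\item For $e=1$ there is one ideal, with $q^{n-j}$ choices.
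\item For $e=2$ and $n=j+1$ there is one ideal, with $q(q-1)$ choices.
\item For $e=2$ and $n=j+2$ there are $q^2+q+1$ ideals, since $\mathfrak a$ has three generators. There are $q^2(q^2-q)$ choices.
\item For $e=3$ and $n=j+2$ there is one ideal, with $q^2\,\#\GL_2(k)$ choices. It has $\sigma=\sigma_4$ by Proposition \ref{three}.
\end{itemize}
Thus $c_{j,j}=1$ and $c_{j+1,j}=\ell_2$, and these two values are also correct for $j=1$. Moreover $c_{3,1}=\ell_3$, while for $j\geq2$ the number $c_{j+2,j}$ equals
\[
c=\frac{u^2(2+u^2)}{d_1}+\frac{u^3s}{d_2}.
\]

Put $w=ty$, and regard $t$ and $w$ as the variables. In the range $n\leq6$ and modulo $t^3$, we have found that
\[
1+C=\frac{1+\ell_2tw+t^2\bigl(\ell_3w+(c-\ell_3)w^2\bigr)}{1-w}.
\]
There are $q$ monic irreducible polynomials of degree one and $(q^2-q)/2$ of degree two. So in the same range the product over $P$ in Lemma \ref{series} equals
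\[
\frac1{1-qw}\Bigl(1+q\ell_2tw+t^2\Bigl(q\ell_3w+\Bigl(q(c-\ell_3)+\frac1{1-u^2}\Bigr)w^2\Bigr)\Bigr).
\]
We multiply by $M(t)=1+t+m_2t^2+\cdots$ and take the coefficient of $w^j$ for $j\geq2$. This gives $G_{j+i,j}=u^{2-j}\delta_i/(1-u)$, where $\delta_0=1$, $\delta_1=1/(1-u)$ and
\[
\delta_2=m_2+\ell_2+\ell_3+u(c-\ell_3)+\frac{u^2}{1-u^2}=\frac{1+u-3u^3-u^4+2u^6}{(1-u^2)\,d_3}.
\]
By \eqref{defZ} we obtain
\begin{align*}
Z_5&=\frac{u^{10}\delta_1+u^{11}}{1-u}+u^7m_3+u^8m_2+u^9+u^{10},\\
Z_6&=\frac{u^{12}\delta_2+u^{13}\delta_1+u^{14}}{1-u}+u^9m_4+u^{10}m_3+u^{11}m_2+u^{12}+u^{13}.
\end{align*}
Inserting \eqref{lowrank} gives the stated values.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Only $n=6$ remains. Put $X=\ell_{6,4}$ and
\[
Y=m_5+\ell_{6,1}+\ell_{6,2}+\ell_{6,3}+\ell_2\ell_4+\eta+u^3/d_3.
\]
The number $Y$ is finite. By \eqref{steps} and Proposition \ref{recursion},
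\begin{equation}\label{system}
m_6=Y+X+u^{10}m_6,\qquad X=u^{12}N_6+Z_6.
\end{equation}
Each $S/\pi S$ has $u^{-4}\qi5$ hyperplanes containing $1$. Truncating as in Section \ref{five}, we get
\[
m_6[h]\leq Y+Z_6+\bigl(u^8\qi5+u^{10}\bigr)m_6[h].
\]
Since $u\leq1/2$, the factor in brackets is less than one. So $m_6$ is finite, and \eqref{defN} applies.

We separate the two unknown terms in \eqref{Gtwo} by writing
\[
G_{6,2}=G+u^{-3}\qi4\,X+u^6\qi5\,m_6.
\]
The second equation in \eqref{system} becomes
\[
\bigl(1+u^9\qi4\bigr)X=u^8\qi5(1-u^{10})\,m_6-u^{12}G+Z_6.
\]
The first gives $X=(1-u^{10})m_6-Y$. Since $1+u^9\qi4-u^8\qi5=1-u^8$, Lemma \ref{Zvalue} yields
\begin{equation}\label{final}
(1-u^8)(1-u^{10})\,m_6=\bigl(1+u^9\qi4\bigr)Y-u^{12}G+u^9\qi4\,m_4.
\end{equation}

Every term on the right is known. With $\Delta=(1-u)^2(1-u^2)^2(1-u^3)$, Lemma \ref{table} and \eqref{vals} give
\[
Y=m_5+\eta+\frac{Y_0}\Delta,\qquad G=\bigl(u^5\qi4+u^8\bigr)m_5+\eta+\frac{G_0}\Delta,
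\]
where
\begin{align*}
Y_0={}&u^3+u^5+u^6-u^9+u^{10}-4u^{11}-2u^{12}-u^{13}+2u^{14}+u^{15}+u^{18},\\
G_0={}&1+u+3u^2+4u^3+4u^4+u^5+u^6-2u^7-5u^8-8u^9-6u^{10}-5u^{11}\\
&+2u^{13}+3u^{14}+3u^{15}+u^{16}+u^{17}+u^{18}.
\end{align*}
After inserting these and the values of $m_4$, $m_5$ and $\eta$, the right hand side of \eqref{final} equals
\[
\frac{P_6(u)}{(1-u)(1-u^3)(1-u^8)}.
\]
This proves the theorem. \qed

\subsection{Examples}

\subsubsection{The algebra $k[[x,y,z]]/\fn^2$}
By \eqref{vals} we have $\sigma_4=(q^5-1)/(q^2-1)$. This equals $(q-1)\#\mathrm{Gr}(2,6)(k)/(q^6-1)$, which is the stringy point count at the vertex of the cone over $\mathrm{Gr}(2,6)$. By \cite{Ka94}, this cone is the transversal singularity of the Hilbert scheme of four points in three-space at $\fn^2$.

\subsubsection{Rank five}
The two methods overlap in $\ell_{5,3}$. Linkage gave the value $u^7\qi3(1+s)/d_3$. Proposition \ref{recursion} and Lemma \ref{Zvalue} give
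\[
\ell_{5,3}=u^7\qi4\,m_5-u^{10}G_{5,2}+u^7\qi3\,m_3.
\]
Evaluating $G_{5,2}$ by \eqref{Gtwo} shows that the two expressions agree. The second one was not used in the proof.

\subsubsection{Symmetry}
The polynomials $P_5$ and $P_6$ are palindromic, so that $m_5(u^{-1})=u^2m_5(u)$ and $m_6(u^{-1})=-m_6(u)$. This is analogous to Voll's functional equation for subring zeta functions \cite{Vo10}. The symmetry plays no role in the proof and is not visible in the individual terms of \eqref{final}.

\section{Applications}\label{apps}

Write $m_n(p)$ for the mass over $\mathbb Z_p$, and put $\alpha_n=\prod_p(1-p^{-1})\,m_n(p)$. Since $P_5$ and $P_6$ have no linear term, Theorem \ref{main} has the following consequence.

\subsection{Densities of orders}

\begin{corollary}
The products $\alpha_5$ and $\alpha_6$ converge absolutely, and
\[
\alpha_5=\zeta(2)\zeta(3)\zeta(8)\prod_pP_5(p^{-1}),\qquad
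\alpha_6=\zeta(3)\zeta(8)^2\zeta(10)\prod_pP_6(p^{-1}).
\]
\end{corollary}

The number $\alpha_5$ is the constant $\alpha$ of \cite{Bh10}. It is proved there that the number of orders of discriminant at most $X$ in totally real quintic fields is asymptotic to $\alpha_5X/240$. The heuristic of \cite{Bh07}, applied to orders, predicts $\alpha_6X/1440$ for orders in totally real sextic fields with Galois group $S_6$. The corollary makes this prediction explicit but does not prove it.

\end{document}
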